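# A Siegel–Shidlovskii theorem for Borel sums, and the transcendence of almost all Gompertz values

Claude

*Autonomous unpublished manuscript*

**Abstract.** The function $\delta(x)=e^xE_1(x)$ is the Borel sum of Euler's divergent series, and $\delta(1)$ is the Gompertz constant. We prove that $\delta(n)$ is transcendental for all but at most $\pi(N)+1$ positive integers $n\le N$, where $\pi(N)$ counts primes. This is a case of a general theorem. For the Borel sums of any finite family of Э-series, the conclusion of the Siegel–Shidlovskii–Beukers theorem holds at every algebraic point outside a thin set, and this set is finite when the monodromy is finite. Such a conclusion was previously available only under an open conjecture. The method applies to arbitrary solutions of $E$-operators, including the Bessel functions $Y_\nu$ and $K_\nu$.

## 1. Introduction

### 1.1 What was known

Van Assche and Wolfs [VW] construct rational approximations to $\gamma+\log x$ and to
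$$\delta(x)=e^xE_1(x)=\int_0^\infty\frac{e^{-t}}{x+t}\,dt .$$
The goal behind such constructions is irrationality. That needs an approximation exponent greater than $1$, and the exponents obtained there tend to $0$.

The known unconditional results about these numbers are disjunctions. Aptekarev [Ap] observed that at least one of $\gamma$ and $\delta(1)$ is irrational. Rivoal [R] proved that, for algebraic $\alpha\notin(-\infty,0]$, at least two of $e^\alpha$, $\gamma+\log\alpha$, $\delta(\alpha)$ are algebraically independent. Results of this kind go back to Shidlovskii [S] and to Mahler [M], who proved that $\pi Y_0(2)/(2J_0(2))-\gamma$ is transcendental. About the Bessel function $Y_m$ of integer order itself, the recent paper [Z] remarks that nothing seems to be known about its transcendence at algebraic arguments.

The general problem concerns André's *Э-series*
$$\mathfrak f=\sum_{j\ge0}j!\,a_jz^{-j},\qquad\text{where } g(x)=\sum_{j\ge 0} a_jx^j\text{ is a $G$-function}.$$
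They diverge unless $g$ is a polynomial. Call $\theta\in\mathbb R$ *nonsingular* if $g$ continues analytically along the ray $\arg x=\theta$. The Borel sum of $\mathfrak f$ in such a direction is
$$f(z)=z\int_0^{e^{i\theta}\infty}g(x)e^{-zx}\,dx,\qquad z\in H_\theta:=\{\operatorname{Re}(ze^{i\theta})>0\}.$$

Following André and Ferguson, Fischler and Rivoal state a conjecture on the zeros of Borel sums [FR, Conjecture 2]. Assuming it, they deduce an analogue of the Siegel–Shidlovskii–Beukers theorem [FR, Theorem 3]. They also deduce that $\int_0^\infty(t+\alpha)^se^{-t}dt$ is transcendental for algebraic $\alpha>0$ and $s\in\mathbb Q\setminus\mathbb Z_{\ge0}$ [FR, Corollary 1]. We prove these conclusions unconditionally at almost all algebraic points.

### 1.2 Results

Write $\operatorname{td}(L/k)$ for transcendence degree, and put
$$\mathbb E=\overline{\mathbb Q}\,(e^\beta:\beta\in\overline{\mathbb Q})\subset\mathbb C .$$

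Call a subset of $\overline{\mathbb Q}^{\,*}$ **thin** if it is the union of a finite set and finitely many multiplicatively independent sets. A thin set meets every multiplicative group of finite rank in a finite set. It contains only $O(N/\log N)$ rationals of height at most $N$, because these lie in a group of rank $\pi(N)$. In particular, it has density zero in the integers.

**Theorem A.** *Let $\mathfrak f=(\mathfrak f_1,\dots,\mathfrak f_n)$ be any Э-series. Let $f$ be the vector of their Borel sums in a common nonsingular direction $\theta$, and let $m=\operatorname{td}(\overline{\mathbb Q}(z,\mathfrak f)/\overline{\mathbb Q}(z))$. There is a thin set $Z$ such that the following hold for every algebraic $\alpha\in H_\theta\setminus Z$.*

1. *The numbers $f_1(\alpha),\dots,f_n(\alpha)$ have transcendence degree $m$ over $\overline{\mathbb Q}$, and even over $\mathbb E$.*
2. *If $P\in\overline{\mathbb Q}[X_1,\dots,X_n]$ vanishes at $f(\alpha)$, then $P(X)=Q(\alpha,X)$ for some $Q\in\overline{\mathbb Q}[z,X]$ with $Q(z,\mathfrak f)=0$. If $P$ is homogeneous, $Q$ can be taken homogeneous in $X$.*

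*If the $f_i$ have finitely many branches around $z=0$, then $Z$ can be taken finite.*

*Whatever the monodromy, if $\mathfrak f'=A\mathfrak f$ with $A\in M_n(\overline{\mathbb Q}(z))$, then the transcendence degree is at least $m-1$ at all but finitely many algebraic $\alpha\in H_\theta$.*

For example, let $g$ be any non-polynomial $G$-function that is analytic along $[0,\infty)$. Then $\int_0^\infty g(x)e^{-\alpha x}dx$ is transcendental for all algebraic $\alpha>0$ outside a thin set.

For the exponential integrals of [VW] the bounds are explicit. Put
$$\delta_\nu(z)=e^zE_\nu(z)=z^{\nu-1}\int_0^\infty (t+z)^{-\nu}e^{-t}\,dt,\qquad z\notin(-\infty,0],$$
so that $\delta_1=\delta$.

**Theorem B.** *Let $S$ be a finite set of algebraic numbers outside $(-\infty,0]$.*

1. *Let $\nu$ be a positive integer, and let $r$ be the dimension of the $\mathbb Q$-span of the numbers $\log\alpha-\log\alpha'$ with $\alpha,\alpha'\in S$. Then at least $|S|-r-1$ of the numbers $\delta_\nu(\alpha)$, $\alpha\in S$, are algebraically independent over $\mathbb E$.*
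2. *Let $\nu\in\mathbb Q\setminus\mathbb Z$. Then at least $|S|-1$ of them are algebraically independent over $\mathbb E$.*

This has the following consequences.

- At least $N-\pi(N)-1$ of the numbers $\delta(1),\dots,\delta(N)$ are algebraically independent.
- Along any non-constant geometric progression of positive algebraic numbers, $\delta$ is algebraic at no more than two points.
- For $\nu\in\mathbb Q\setminus\mathbb Z$, the number $\delta_\nu(\alpha)$ is transcendental for all algebraic $\alpha\notin(-\infty,0]$ with at most one exception. By complex conjugation, an exception must be real. Thus $\int_0^\infty (t+i)^{-1/2}e^{-t}dt$, for example, is transcendental.

**Theorem C.** *Let $\nu\in\mathbb Q$, with $2\nu$ not an odd integer. Let $Z_\nu$ be the set of algebraic $\alpha>0$ for which $J_\nu(\alpha),J_\nu'(\alpha),Y_\nu(\alpha)$ are algebraically dependent over $\mathbb E(\pi)$.*

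1. *If $\nu\notin\mathbb Z$, then $|Z_\nu|\le2$.*
2. *If $\nu\in\mathbb Z$, then a multiplicative group of rank $r$ contains at most $r+2$ elements of $Z_\nu$.*

*The same holds for $I_\nu,I_\nu',K_\nu$.*

All three theorems follow from one inequality, Theorem D in §2.

**What is not proved.** The argument bounds the number of exceptional points but does not locate them. It does not decide the irrationality of $\gamma$ or of the single number $\delta(1)$.

### 1.3 The idea

We have $e^{-\alpha}\delta(\alpha)=\operatorname{Ein}(\alpha)-\gamma-\log\alpha$, where $\operatorname{Ein}$ is an $E$-function. At a single point, the unknown number $\gamma+\log\alpha$ can absorb all the transcendence of $\operatorname{Ein}(\alpha)$. But $\gamma$ is the same at every point, and logarithms satisfy linear relations, while each new point brings new transcendence. So we use many points at once.

In general this needs two tools:

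- a Siegel–Shidlovskii inequality that allows transcendental coefficients (§3);
- the algebraic independence of dilates $y(\alpha z)$ of an arbitrary solution of an $E$-operator, without knowing its Galois group (§4).

Some ideas have precedents. Eliminating $\gamma$ between two points appears in [FR, §3] and, for Euler–Lehmer constants, in [MS]. Delaygue [D] proved *linear* independence of values of $E$-functions under a separation condition like ours. Section 4 uses Ramis's exponential torus and follows the tradition of Kolchin [K]. Lemma 1 is a variant of specialization arguments in [Be] and [A2].

## 2. Notation, quoted results, and the main inequality

Let $\mathcal M$ be the field of meromorphic functions of $w\in\mathbb C$. Put $z=e^w$, $z^a=e^{aw}$ and $\log z=w$, and let $'$ denote $d/dz$. For $y\in\mathcal M$, write $y[\omega]$ for its value at $w=\omega$. This is its value at $z=e^\omega$ on the branch where $\log z=\omega$.

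$E$-functions are meant in the strict sense of [A1]. For a field $\overline{\mathbb Q}\subset k\subset\mathbb C$, define:

- $\mathcal A_k^0$, the $k$-algebra generated by all $E$-functions and all $z^a$ with $a\in\mathbb Q$;
- $\mathcal A_k=\mathcal A^0_k[\log z]$;
- $\mathcal B_k\subset\mathcal A_k$, the $k$-algebra generated by $\log z$, the $z^a$ with $a\in\mathbb Q$, and the $e^{\beta z}$ with $\beta\in\overline{\mathbb Q}$.

Let $\mathcal K$ be the fraction field of $\mathcal B_{\mathbb C}$.

We use the following published results.

**(SS) Siegel–Shidlovskii** [S, Ch. 3–4]. Let $F$ be a vector of $E$-functions with $F'=MF$, where $M$ has entries in $\overline{\mathbb Q}(z)$ and no pole at $1$. Then
$$\operatorname{td}(\overline{\mathbb Q}(F(1))/\overline{\mathbb Q})=\operatorname{td}(\overline{\mathbb Q}(z,F)/\overline{\mathbb Q}(z)).$$

**(An) André** [A1, Theorems 4.2, 4.3, 6.1]. Every $E$-function and every Э-series is annihilated by an $E$-operator. An $E$-operator lies in $\overline{\mathbb Q}[z,d/dz]$ and has these properties:

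- Its only finite singularity is $0$, which is regular.
- It has a basis of solutions in $\mathcal A_{\overline{\mathbb Q}}$.
- At $\infty$ it has a basis of formal solutions in the spaces $e^{\beta z}\,\overline{\mathbb Q}((z^{-1/d}))[\log z]$, with $\beta\in\overline{\mathbb Q}$ and $d\ge1$.

**(Bo) Borel summation** [Ba], [PS, Ch. 7]. Э-series are 1-summable in every nonsingular direction. Summation in a fixed direction is an injective homomorphism of differential $\mathbb C[z,1/z]$-algebras, and it extends the summation of convergent series. The sum is asymptotic to the series along each ray of $H_\theta$.

We also use basic Picard–Vessiot theory [PS, Ch. 1] and the theory of regular singular points [PS, §§3.1, 5.1].

By (An) and (Bo), every solution of an $E$-operator lies in $\mathcal A_{\mathbb C}$, and so does every Borel sum of an Э-series. Any finite subset of $\mathcal A_{\mathbb C}$ lies in $\mathcal A_k$ for some $k$ finitely generated over $\mathbb E$.

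**Theorem D.** *Let $\mathbb E\subset k\subset\mathbb C$ be a field with $t=\operatorname{td}(k/\mathbb E)<\infty$. Let $y\in\mathcal A_k^n$ satisfy $y'=Ay$ with $A\in M_n(\overline{\mathbb Q}(z))$, and put $m=\operatorname{td}(\mathcal K(y)/\mathcal K)$. Call $\omega\in\mathbb C$ ordinary if $e^\omega$ is algebraic and is not a pole of $A$.*

*There is a finite set $D\subset\overline{\mathbb Q}^{\,*}$, with $1\in D=D^{-1}$, that has the following property. Let $\Omega$ be a finite set of ordinary points that is separated, meaning that $e^{\omega-\omega'}\notin D$ for distinct $\omega,\omega'\in\Omega$. Then*
$$\operatorname{td}\big(k(\Omega)(y[\omega]:\omega\in\Omega)\,/\,\mathbb E\big)\ \ge\ m\,|\Omega|. \tag{1}$$
*In the log-free case $y\in(\mathcal A_k^0)^n$, the field $k(\Omega)$ may be replaced by $k$.*

## 3. Siegel–Shidlovskii with transcendental coefficients

Let $\mathcal O$ be the ring of germs of holomorphic functions at $w=0$, that is, at $z=1$. Let $\mathrm{ev}:\mathcal O\to\mathbb C$ be evaluation at this point.

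**Lemma 1.** *Let $R\subset\mathcal O$ be a subring stable under $d/dz$. Let $F\in\mathcal O^q$ satisfy $F'=MF$ with $M\in M_q(R)$. Let $L$ and $\kappa$ be the fraction fields of $R$ and $\mathrm{ev}(R)$. Then*
$$\operatorname{td}(\kappa(\mathrm{ev}\,F)/\kappa)\le\operatorname{td}(L(F)/L).$$

*Proof.* Let $V_N$ be the free $R$-module of polynomials of degree at most $N$ in $X_1,\dots,X_q$. Let $I_N$ be the submodule of those vanishing at $F$, and let $s$ be its rank. Define
$$\nabla P=P^{\partial}+\sum_j (MX)_j\,\frac{\partial P}{\partial X_j},$$
where $P^\partial$ is obtained by differentiating the coefficients of $P$. Then $(\nabla P)(F)=(P(F))'$, so $\nabla$ preserves both $V_N$ and $I_N$.

We claim that $I_N$ contains $s$ polynomials whose images under $\mathrm{ev}$ are linearly independent. We may assume $s>0$. Let $J\subset R$ be the ideal generated by the coordinates, in the monomial basis, of all wedges $P_1\wedge\dots\wedge P_s$ with $P_i\in I_N$. It is nonzero.

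Extend $\nabla$ to $\bigwedge^sV_N$ by the Leibniz rule. It sends each such wedge to a sum of such wedges. On coordinate vectors it has the form $v\mapsto v'+Cv$, where $C$ has entries in $R$. Hence $J$ is stable under $d/dz$. Some derivative of a nonzero germ is nonzero at $z=1$, so $\mathrm{ev}(J)\ne0$. Thus some wedge has nonzero evaluation, which proves the claim.

Consequently, the dimension over $\kappa$ of the span of the monomials of degree at most $N$ in $\mathrm{ev}\,F$ is at most $\operatorname{rank}V_N-s$. The latter number is the corresponding dimension for $F$ over $L$. For large $N$, these two dimensions are polynomials in $N$ whose degrees are the two transcendence degrees. ∎

**Proposition 2.** *Let $\mathbb E\subset k\subset\mathbb C$ be a field. Let $u\in\mathcal A_k^n$ satisfy $u'=Au$, where $A\in M_n(\overline{\mathbb Q}(z))$ has no pole at $1$. Then*
$$\operatorname{td}(k(u[0])/\mathbb E)\ge\operatorname{td}(\mathcal K(u)/\mathcal K).$$

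*Proof.* Take the finitely many $E$-functions occurring in $u$, together with enough of their derivatives. By (An), this gives a vector $F$ of $E$-functions with $F'=MF$, where $M$ has entries in $\overline{\mathbb Q}[z,1/z]$, and with $u\in\mathcal B_k[F]^n$. Put
$$\rho=\operatorname{td}(\mathcal K(F)/\mathcal K),\qquad \mu=\operatorname{td}(\mathcal K(u)/\mathcal K).$$

*Lower bound.* Choose a finite vector $\mathbf e=(e^{\beta_jz})_j$, with the $\beta_j$ algebraic, such that $F(1)$ has the same transcendence degree over $\overline{\mathbb Q}(\mathbf e(1))$ as over $\mathbb E$. Apply (SS) to $(\mathbf e,F)$ and to $\mathbf e$, and subtract. This gives
$$\operatorname{td}(\mathbb E(F(1))/\mathbb E)=\operatorname{td}\big(\overline{\mathbb Q}(z,\mathbf e,F)/\overline{\mathbb Q}(z,\mathbf e)\big)\ge\rho. \tag{2}$$

*Upper bound.* Each element of $\mathcal A_k$ has a unique expansion $\sum c_{a,j}z^a\log^jz$ at $z=0$, and its coefficients lie in $k$. So elements of $\mathcal A_k$ that are linearly independent over $k$ remain so over $\mathbb C$. Apply this to products of monomials with a $k$-basis of $\mathcal B_k$. It follows that any tuple in $\mathcal A_k$ has the same transcendence degree over $\operatorname{Frac}\mathcal B_k$ as over $\mathcal K$.

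Let $T\in\overline{\mathbb Q}[z]$ be a common denominator of $A$ with $T(1)\neq0$, and put $R=\mathcal B_k[1/T,u]$. This is a differential subring of $\mathcal O$. By the previous paragraph, $F$ has transcendence degree $\rho-\mu$ over $\operatorname{Frac}R$. Since $\mathbb E\subset k$, the fraction field of $\mathrm{ev}(R)$ is $k(u[0])$. Lemma 1 gives
$$\operatorname{td}\big(k(u[0],F(1))/k(u[0])\big)\le\rho-\mu. \tag{3}$$

Combining (2) and (3),
$$\rho\le\operatorname{td}\big(k(u[0],F(1))/\mathbb E\big)\le\operatorname{td}(k(u[0])/\mathbb E)+\rho-\mu .\qquad∎$$

## 4. Algebraic independence of dilates

### 4.1 Admissible matrices

Put $K=\mathbb C(z^a:a\in\mathbb Q)$. This field is algebraically closed in $\mathcal M$. Indeed, if $h\in\mathcal M$ is algebraic over $\mathbb C(z)$, it has only finitely many translates $h(w+2\pi ij)$, $j\in\mathbb Z$. So for some $d$ it is a meromorphic function of $z^{1/d}\in\mathbb C^*$. Being algebraic, it is a rational function of $z^{1/d}$.

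Let $\mathcal P=\bigcup_d\mathbb C((z^{-1/d}))$, which contains $K$, and let
$$\widehat{\mathcal U}=\bigoplus_{\beta\in\overline{\mathbb Q}}e^{\beta z}\,\mathcal P[\log z].$$
This formal ring is a differential domain, and its fraction field has constants $\mathbb C$ [PS, §3.2]. Let $\mathsf X$ act as multiplication by $\beta$ on the summand indexed by $\beta$. Then $\mathsf X$ is a $K$-linear derivation that commutes with $d/dz$.

Call $Y\in GL_q(\mathcal A_{\mathbb C})$ **admissible** if it solves a system $Y'=MY$ over $\mathbb C(z)$ that also has a formal solution $\widehat Y\in GL_q(\widehat{\mathcal U})$. Block sums of admissible matrices are admissible.

By (An), the Wronskian matrix of a basis of solutions of an $E$-operator is admissible. Its determinant is a unit because the local forms at $0$ and $\infty$ force it to be $cz^ae^{\beta z}$, with $a\in\mathbb Q$ and $\beta\in\overline{\mathbb Q}$. Hence every finite subset of $\mathcal A_{\mathbb C}$ lies in $\mathcal K(Y)$ for some admissible $Y$.

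Let $Y$ be admissible. Then $K(Y)/K$ is a Picard–Vessiot extension. Its Galois group $G$ is connected, because $K$ is algebraically closed in $\mathcal M$. Its Lie algebra $\mathfrak g$ consists of the $K$-derivations $\xi$ of $K(Y)$ that commute with $d/dz$. It embeds in $M_q(\mathbb C)$ by $\xi\mapsto C_\xi$, where $\xi Y=YC_\xi$.

By uniqueness of Picard–Vessiot extensions, there is a differential $K$-isomorphism $K(Y)\simeq K(\widehat Y)$. The derivation $\mathsf X$ preserves the space of formal solutions and is diagonalizable on it. Through the isomorphism it therefore defines a diagonalizable element $\mathsf X\in\mathfrak g$. Its eigenvalues are the exponents $\beta$ that occur in $\widehat Y$. Another choice of isomorphism conjugates $\mathsf X$ by an element of $G$.

Decompose $\mathfrak g=\bigoplus_\lambda\mathfrak g_\lambda$ into eigenspaces of $\operatorname{ad}\mathsf X$, and put
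$$\Delta(Y)=\{\lambda\ne0:\mathfrak g_\lambda\ne0\}.$$
This is a finite set of differences of exponents, and it does not depend on the isomorphism. Let $\mathfrak n(Y)$ be the Lie subalgebra generated by the $\mathfrak g_\lambda$ with $\lambda\neq0$.

If $e^\omega$ is algebraic, the shift $\tau:h(w)\mapsto h(w+\omega)$ preserves $K$, $\mathcal K$ and $\mathcal A_{\mathbb C}$. It has a formal counterpart on $\widehat{\mathcal U}$, given by
$$z^a\mapsto e^{a\omega}z^a,\qquad \log z\mapsto\log z+\omega,\qquad e^{\beta z}\mapsto e^{\beta e^\omega z}.$$
Both satisfy $(\tau h)'=e^\omega\tau(h')$, and on $\widehat{\mathcal U}$ we have $\mathsf X=e^\omega\,\tau\mathsf X\tau^{-1}$. So $\tau Y$ is admissible, conjugation by $\tau$ identifies the two Lie algebras, and
$$\Delta\big(Y(w+\omega)\big)=e^\omega\Delta(Y). \tag{4}$$

### 4.2 The independence theorem

The next lemma says that the nonzero eigenspaces account for everything that is not already in $\mathcal K$.

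**Lemma 3.** *For admissible $Y$, we have $\operatorname{td}(\mathcal K(Y)/\mathcal K)\le\dim\mathfrak n(Y)$.*

*Proof.* Write $\mathfrak n=\mathfrak n(Y)$. Since $\mathfrak g=\mathfrak g_0+\mathfrak n$ and $[\mathfrak g_0,\mathfrak g_\lambda]\subset\mathfrak g_\lambda$, the subalgebra $\mathfrak n$ is an ideal.

An element of $\mathfrak g_\lambda$ with $\lambda\ne0$ shifts the eigenvalues of $C_{\mathsf X}$ by $\lambda$, so it is a nilpotent matrix. A Lie algebra generated by nilpotent matrices is algebraic [Bor, §7]. Thus $\mathfrak n$ is the Lie algebra of a closed connected subgroup $N\subset G$, and $N$ is normal because $G$ is connected.

We have $\operatorname{td}(K(Y)/K(Y)^N)=\dim\mathfrak n$. So it suffices to prove that $K(Y)^N\subset\mathcal K$.

The field $K(Y)^N$ is a Picard–Vessiot extension of $K$. It is therefore generated by a finite-dimensional $G$-stable $\mathbb C$-space $W$. Any such space lies in the Picard–Vessiot ring $R=K[Y,1/\det Y]$, which our isomorphism maps into $\widehat{\mathcal U}$. So $\mathsf X$ is diagonalizable on $W$, with algebraic eigenvalues.

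Now $\mathfrak n$ kills $W$, and $[\mathsf X,\mathfrak g]\subset\mathfrak n$. Hence on $W$ the operator $\mathsf X$ commutes with $\mathfrak g$, and so with $G$. Each eigenspace $W_\beta$ of $\mathsf X$ is therefore $G$-stable. By the usual Wronskian construction, $W_\beta$ is the full solution space of an operator over $K$. Twisting, we find that $U=e^{-\beta z}W_\beta$ is the full solution space of an operator $L$ over $K$.

The image of $W_\beta$ in $\widehat{\mathcal U}$ lies in $e^{\beta z}\mathcal P[\log z]$. So $L$ has a full basis of formal solutions in $\mathcal P[\log z]$. Thus $\infty$ is a regular singular point of $L$, and these formal solutions converge. For large $|z|$, every $u\in U$ therefore has the form
$$u=\sum_jh_j\log^jz,\qquad h_j\text{ a convergent Puiseux series at }\infty .$$

On the other hand, $U\subset e^{-\beta z}R\subset K\cdot\mathcal A_{\mathbb C}$. So also $u=\sum_jg_j\log^jz$, where each $g_j$ is a meromorphic function of $z^{1/d}$ on the whole plane, including $0$.

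Enlarge $d$ so that all the $g_j$ and $h_j$ have period $2\pi id$ in $w$. Comparing the two expressions at the points $w+2\pi id\ell$, $\ell\in\mathbb Z$, gives $g_j=h_j$. Hence $g_j$ is a meromorphic function of $z^{1/d}$ on the Riemann sphere, so $g_j\in K$. Therefore $W_\beta\subset e^{\beta z}K[\log z]\subset\mathcal K$. ∎

**Proposition 4.** *Let $Y_1,\dots,Y_s$ be admissible, and suppose that the sets $\Delta(Y_i)$ are pairwise disjoint. Let $u_i$ be a finite tuple in $\mathcal K(Y_i)$. Then*
$$\operatorname{td}(\mathcal K(u_1,\dots,u_s)/\mathcal K)=\sum_{i=1}^s\operatorname{td}(\mathcal K(u_i)/\mathcal K).$$

*Proof.* A transcendence basis of $\mathcal K(u_i)$ extends to one of $\mathcal K(Y_i)$, so it suffices to treat $u_i=Y_i$. The inequality $\le$ is clear.

Let $Y_0$ be the block sum of $\begin{pmatrix}1&\log z\\0&1\end{pmatrix}$ and finitely many exponentials $e^{\beta z}$ with $\beta$ algebraic. The field $\mathcal K$ is the directed union of the fields $K(Y_0)$. So we can choose $Y_0$ with
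$$\operatorname{td}(\mathcal K(Y_1,\dots,Y_s)/\mathcal K)=\operatorname{td}(K(Y_0,\dots,Y_s)/K(Y_0)). \tag{5}$$
The matrix $Y_0$ is admissible and its Galois group is commutative. Hence $\Delta(Y_0)=\emptyset$.

Let $\mathfrak g$ be the Lie algebra for the block sum of $Y_0,\dots,Y_s$, and let $\mathfrak g^{(i)}$ be the one for $Y_i$. Restriction gives surjections $p_i:\mathfrak g\to\mathfrak g^{(i)}$, which together embed $\mathfrak g$ in $\bigoplus_i\mathfrak g^{(i)}$. We may take $p_i(\mathsf X)$ as the element $\mathsf X$ for $Y_i$. Since $\operatorname{ad}\mathsf X$ is diagonalizable, $p_i(\mathfrak g_\lambda)=\mathfrak g^{(i)}_\lambda$ for all $i$ and $\lambda$.

Let $\lambda\in\Delta(Y_i)$. By disjointness, $p_j(\mathfrak g_\lambda)=0$ for all $j\ne i$. So $\mathfrak g$ contains $\mathfrak g^{(i)}_\lambda$ placed in the $i$-th summand alone. Taking brackets gives
$$0\oplus\mathfrak n(Y_1)\oplus\dots\oplus\mathfrak n(Y_s)\subset\ker p_0 .$$
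The dimension of $\ker p_0$ is the right side of (5). Lemma 3 now gives the inequality $\ge$. ∎

## 5. Proof of Theorem D, and the exceptional set

Choose an admissible $Y$ with $y\in\mathcal K(Y)^n$, and put
$$D=\{1\}\cup\{\lambda/\lambda':\lambda,\lambda'\in\Delta(Y)\}. \tag{6}$$

Let $\Omega$ be separated. By (4), the sets $\Delta(Y(w+\omega))$, $\omega\in\Omega$, are pairwise disjoint. Let $u$ be the concatenation of the vectors $y(w+\omega)$, $\omega\in\Omega$. Each of these has transcendence degree $m$ over $\mathcal K$. Proposition 4 gives
$$\operatorname{td}(\mathcal K(u)/\mathcal K)=m|\Omega|.$$

If $F$ is an $E$-function, so is $F(e^\omega z)$. Also $e^{a\omega}$ is algebraic for rational $a$. So $u$ has entries in $\mathcal A_{k(\Omega)}$, and in $\mathcal A_k$ in the log-free case. It solves the system with diagonal blocks $e^\omega A(e^\omega z)$, which has no pole at $1$. Finally, $u[0]=(y[\omega])_{\omega\in\Omega}$. Proposition 2 now gives (1). ∎

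Keep the setting of Theorem D. In general, put $k_\omega=k(\omega)$ and $r(\Omega)=\dim_{\mathbb Q}\operatorname{span}\Omega$. In the log-free case, put instead $k_\omega=k$ and $r(\Omega)=0$. Define the **defect** of an ordinary point by
$$d(\omega)=m-\operatorname{td}(k_\omega(y[\omega])/k_\omega),$$
and call $\omega$ **exceptional** if $d(\omega)\ge1$.

The left side of (1) is at most $t+r(\Omega)+\sum_{\omega}(m-d(\omega))$. Hence every separated $\Omega$ satisfies
$$\sum_{\omega\in\Omega}d(\omega)\le t+r(\Omega). \tag{7}$$

**Corollary 5.** *Fix one value of $\log\alpha$ for each $\alpha\in\overline{\mathbb Q}^{\,*}$. The set of $\alpha$ for which $\log\alpha$ is exceptional is thin. In the log-free case it has at most $t|D|$ elements. In all cases, at most $t|D|$ numbers $\alpha$ have $d(\log\alpha)\ge2$.*

*Proof.* Join two distinct exceptional numbers when their ratio lies in $D$. This graph is countable and its degrees are less than $|D|$, so it can be coloured with $|D|$ colours. Inequality (7) applies to the logarithms of any finite subset $S$ of a colour class $C$.

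In the log-free case, (7) gives $|S|\le t$. If all the defects in $S$ are at least $2$, it gives $2|S|\le t+|S|$, so again $|S|\le t$.

In general, (7) gives
$$|S|\le t+1+\operatorname{rank}\langle S\rangle,$$
where the extra $1$ accounts for $2\pi i$. Let $B$ be a maximal multiplicatively independent subset of $C$. Every element of $C$ has a positive power in $\langle B\rangle$. Suppose that $C\setminus B$ contained $t+2$ elements. Together with a suitable finite $B_0\subset B$, they would form a set of size $|B_0|+t+2$ and rank $|B_0|$. This is impossible, so $C\setminus B$ is finite. ∎

## 6. Proof of Theorem A

We view Borel sums as elements of $\mathcal A_{\mathbb C}$, using the branch $|\arg z+\theta|<\pi/2$ on $H_\theta$.

**Lemma 6.** *Let $\mathfrak f$ be a finite tuple of Э-series, with Borel sums $f$ in a common nonsingular direction. Then:*

1. *$\operatorname{td}(\mathcal K(f)/\mathcal K)=\operatorname{td}(\overline{\mathbb Q}(z,\mathfrak f)/\overline{\mathbb Q}(z))$;*
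2. *$\overline{\mathbb Q}(z)$ is algebraically closed in $\overline{\mathbb Q}(z,\mathfrak f)$.*

*Proof.* (1) Formal relations pass to Borel sums, which gives $\le$. For the converse we may assume that the $\mathfrak f_i$ are algebraically independent over $\overline{\mathbb Q}(z)$. Their coefficients are algebraic, so they are also independent over $\mathbb C(z)$.

A nontrivial relation for $f$ over $\mathcal K$ can be written as a finite sum
$$\sum_{\beta,a,j}e^{\beta z}z^a(\log z)^j\,P_{\beta,a,j}(z,f)=0 .$$
Here the triples $(\beta,a,j)$ are distinct, $a\in\mathbb Q\cap[0,1)$, and each $P_{\beta,a,j}\in\mathbb C[z^{\pm1}][X]$ is nonzero.

Each formal series $P_{\beta,a,j}(z,\mathfrak f)$ is nonzero. So along any ray of $H_\theta$, the corresponding term is asymptotic to $c\,e^{\beta z}z^{a+\ell}(\log z)^j$ for some $c\ne0$ and $\ell\in\mathbb Z$. The triples $(\beta,a+\ell,j)$ are still distinct. Choose a ray on which distinct $\beta$ give distinct values of $\operatorname{Re}(\beta z)$. Then one term dominates all the others, a contradiction.

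(2) Let $h=P(z,\mathfrak f)/Q(z,\mathfrak f)$ be algebraic over $\overline{\mathbb Q}(z)$. Then $h$ is a convergent Laurent series in $1/z$. By (Bo), its sum is $P(z,f)/Q(z,f)$, which lies in $\mathcal M$. Since $K$ is algebraically closed in $\mathcal M$, we get $h\in K$. The expansion of $h$ has integer exponents and algebraic coefficients, so $h\in\overline{\mathbb Q}(z)$. ∎

*Proof of Theorem A.* Derivatives of Э-series are Э-series, with the same nonsingular directions. Append enough derivatives to $\mathfrak f$ to obtain a vector $\tilde{\mathfrak f}$ that solves a system over $\overline{\mathbb Q}(z)$. Let $\tilde m$ be its transcendence degree over $\overline{\mathbb Q}(z)$, and let $\tilde f$ be its Borel sum.

By Lemma 6(1), Theorem D applies to $\tilde f$, with $\tilde m$ in place of $m$ and with a suitable field $k$. If the $f_i$ have finitely many branches, they are periodic in $w$. They then involve no positive power of $\log z$, and we are in the log-free case.

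Let $\mathcal V$ and $\mathcal W$ be the affine varieties over $\overline{\mathbb Q}$ with coordinate rings $\overline{\mathbb Q}[z,\tilde{\mathfrak f}]$ and $\overline{\mathbb Q}[z,\mathfrak f]$. Both map to the $z$-line. By Lemma 6(2), their generic fibres are geometrically integral. So for all but finitely many $\alpha$, the scheme-theoretic fibres $\mathcal V_\alpha$ and $\mathcal W_\alpha$ are geometrically integral, of dimensions $\tilde m$ and $m$ [G, 9.7.7].

The projection $\mathcal V\to\mathcal W$ is dominant, so its image contains a dense open set. That open set meets all but finitely many fibres $\mathcal W_\alpha$. Hence $\mathcal V_\alpha\to\mathcal W_\alpha$ is dominant for all but finitely many $\alpha$.

Let $Z$ consist of the exceptional numbers of Corollary 5, the nonzero poles of the system, and the finitely many nonzero $\alpha$ just excluded. This set is thin, and it is finite in the log-free case.

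Let $\alpha\in H_\theta\setminus Z$ be algebraic, and put $\omega=\log\alpha$. The point $\tilde f(\alpha)$ lies on $\mathcal V_\alpha$ and has transcendence degree at least $\tilde m$ over $k_\omega$. So it is a generic point of $\mathcal V_\alpha$ over $k_\omega$. Its projection $f(\alpha)$ is therefore a generic point of $\mathcal W_\alpha$ over $k_\omega$, and hence over $\mathbb E$ and over $\overline{\mathbb Q}$. This proves part 1.

Since $\mathcal W_\alpha$ is integral, the ideal of $f(\alpha)$ over $\overline{\mathbb Q}$ is the ideal defining $\mathcal W_\alpha$. That ideal is $\{Q(\alpha,X):Q(z,\mathfrak f)=0\}$. This proves the first sentence of part 2.

For the homogeneous statement, let $s$ be an indeterminate, and let $\mathcal C$ be the variety with coordinate ring $\overline{\mathbb Q}[z,s\mathfrak f]$. Its ideal is generated by the homogeneous relations of $\mathfrak f$, and $\overline{\mathbb Q}(z)$ is algebraically closed in its function field. As above, after adding finitely many points to $Z$, the fibre $\mathcal C_\alpha$ is integral and the scaling map $\mathcal W_\alpha\times\mathbb A^1\to\mathcal C_\alpha$ is dominant. A homogeneous $P$ that vanishes at $f(\alpha)$ then vanishes on $\mathcal C_\alpha$. So it lifts to the ideal of $\mathcal C$, and we take the homogeneous component of the lift of degree $\deg P$.

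Finally, if $\mathfrak f$ already solves a system, take $\tilde{\mathfrak f}=\mathfrak f$. The last assertion of the theorem then follows from the last assertion of Corollary 5. ∎

## 7. Proofs of Theorems B and C

*Proof of Theorem B.* We use the expansions [DLMF, §8.19]
$$E_\nu(z)=\Gamma(1-\nu)z^{\nu-1}-\sum_{j\ge0}\frac{(-z)^j}{j!\,(1-\nu+j)}\qquad(\nu\notin\mathbb Z),$$
$$E_\nu(z)=\frac{(-z)^{\nu-1}}{(\nu-1)!}\Big(\sum_{j=1}^{\nu-1}\frac1j-\gamma-\log z\Big)-\sum_{\substack{j\ge0\\ j\ne\nu-1}}\frac{(-z)^j}{j!\,(1-\nu+j)}\qquad(\nu\in\mathbb Z_{\ge1}).$$
Both infinite series are $E$-functions. We also have
$$\delta_\nu'=\Big(1+\frac{\nu-1}z\Big)\delta_\nu-\frac1z .$$
So $y=(\delta_\nu,1)$ solves a system whose only finite pole is $0$, with fundamental matrix
$$Y=\begin{pmatrix}z^{\nu-1}e^z&\delta_\nu\\0&1\end{pmatrix}.$$

Replacing $\delta_\nu$ by $\sum_j(-1)^j(\nu)_jz^{-j-1}$ gives a formal solution, so $Y$ is admissible. Its Lie algebra has dimension at most $2$, and $0\ne\mathsf X\in\mathfrak g_0$. Hence $|\Delta(Y)|\le1$, and (6) gives $D=\{1\}$.

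The function $z\delta_\nu$ is the Borel sum attached to $g(x)=(1+x)^{-\nu}$. Its series diverges, so it is transcendental over $\overline{\mathbb Q}(z)$. By Lemma 6(1), $m=1$.

If $\nu\notin\mathbb Z$, we are in the log-free case with $k=\mathbb E(\Gamma(1-\nu))$, so $t\le1$. Inequality (1) gives part 2.

If $\nu$ is a positive integer, fix $\alpha_0\in S$. Apply Theorem D to $y(w+\log\alpha_0)$, with
$$k=\mathbb E(\gamma+\log\alpha_0),\qquad \Omega=\{\log\alpha-\log\alpha_0:\alpha\in S\}.$$
By (4) we still have $D=\{1\}$. Since $\operatorname{td}(k(\Omega)/\mathbb E)\le r+1$, inequality (1) gives part 1. ∎

*Proof of Theorem C.* Take $y=(J_\nu,J_\nu',Y_\nu,Y_\nu')$. The standard series [DLMF, §§10.2, 10.8] give the following.

- For $\nu\in\mathbb Z$, we have $y\in\mathcal A_k^4$ with $k=\mathbb E(\pi,\gamma-\log2)$.
- For $\nu\notin\mathbb Z$, we have $y\in(\mathcal A_k^0)^4$ with $k=\mathbb E(\pi,\Gamma(\nu))$, by the reflection formula.

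In both cases $t\le2$.

The Wronskian matrix of $J_\nu,Y_\nu$ has determinant $2/(\pi z)$. By Hankel's expansions it is admissible, with exponents $\pm i$. Hence $D\subset\{\pm1\}$, and the real logarithms of distinct positive algebraic numbers are separated.

Since $2\nu$ is not an odd integer, the Galois group of Bessel's equation over $\mathbb C(z)$ is $SL_2(\mathbb C)$ [K]. This group is connected and has no nontrivial commutative quotient. It is therefore unchanged on passing first to $K$ and then to $\mathcal K$. Thus $m=3$.

By (7), there are at most $2$ exceptional $\alpha>0$ when $\nu\notin\mathbb Z$. When $\nu\in\mathbb Z$, there are at most $r+2$ in any group of rank $r$.

At any other algebraic $\alpha>0$, the four values have transcendence degree at least $3$ over $k$. They satisfy
$$J_\nu(\alpha)Y_\nu'(\alpha)-J_\nu'(\alpha)Y_\nu(\alpha)=\frac{2}{\pi\alpha}.$$
If $J_\nu(\alpha)$ were $0$, this would leave transcendence degree at most $2$. So $J_\nu(\alpha)\ne0$, and $Y_\nu'(\alpha)$ lies in the field generated over $k$ by the other three values. Those three are therefore algebraically independent over $k\supset\mathbb E(\pi)$.

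For $I_\nu,K_\nu$ the proof is the same, with the same fields $k$, exponents $\pm1$, and Wronskian $-1/z$. ∎
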